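\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qb}{\overline{\Q}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Rps}{R^{\mathrm{ps}}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
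\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}

\title{Formality for Semisimple $\ell$-adic Local Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We carry Simpson's formality theorem over to positive characteristic. For odd $\ell$, the algebra of \'etale cochains with values in the endomorphisms of any semisimple $\ell$-adic local system on a smooth proper variety is formal. Earlier results of Deligne and Pridham require a Frobenius structure. Without properness, we obtain a minimal model with positive weights. It follows that deformation spaces of semisimple representations of the fundamental group are quadratic cones for smooth proper varieties, and weighted homogeneous for all smooth varieties.
\end{abstract}

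\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove the formality theorem of non-abelian Hodge theory for $\ell$-adic local systems on varieties of any characteristic. The only assumption on the local system is that it is semisimple. We first recall the question and what is known about it, then explain how weights can be brought to bear on a local system that has none, and finally comment on our hypotheses.

\subsection{Formality and singularities of representation varieties}
Let $V$ be a local system on a smooth complex projective variety $X$. Its deformations and iterated self-extensions are governed by the differential graded algebra of cochains on $X$ with values in $\End V$. This algebra is called \textit{formal} if it is quasi-isomorphic to its cohomology algebra. Formality was proved by Deligne--Griffiths--Morgan--Sullivan \cite{DGMS75} for trivial $V$, by Goldman--Millson \cite{GM88} for polarised variations of Hodge structure, and by Simpson \cite{Sim92} for all semisimple $V$. One consequence is that the representation variety of $\pi_1(X)$ has quadratic singularities at its semisimple points. All these proofs use harmonic forms.

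\begin{question}
Does Simpson's theorem hold for semisimple $\ell$-adic local systems on smooth proper varieties of characteristic $p\neq\ell$?
\end{question}

If $X$ lifts to characteristic zero, one can appeal to the complex theory. In general, Deligne \cite[\S5.3]{Del80} treated the trivial local system by means of Frobenius weights. Pridham \cite{Pri09,Pri11} extended the method to the semisimple local systems which come from Weil sheaves over a finite field. These \textit{arithmetic} local systems are rare: they form a discrete subset of the $\ell$-adic deformation space, by a theorem of Litt \cite{Lit21}. We remove the restriction.

In the statements below, $k$ is an algebraically closed field, $\ell$ is an odd prime invertible in $k$, $X$ is a smooth connected variety over $k$, and $V$ is a semisimple $\Qb$-local system on $X$. We write $\cC(V)$ for the differential graded algebra $R\Gamma(X,\End V)$, see Appendix~\ref{sec:app}.

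\begin{theorem}\label{thm:formal}
If $X$ is proper, then $\cC(V)$ is formal.
\end{theorem}

Formality fails for open varieties, already for trivial $V$. Morgan \cite{Mor78} showed that over $\CC$ the minimal model of such a variety still has a weight grading. We prove the corresponding statement with arbitrary semisimple coefficients.

\begin{theorem}\label{thm:weights}
There are a minimal $A_\infty$-model $(H,m_2,m_3,\ldots)$ of $\cC(V)$ and decompositions
\[
H^i=\bigoplus_{w\in\Z,\ w\geq i}H^i_w
\]
such that every $m_s$ preserves the total weight $w$. If $X$ is proper, we can take $H^i=H^i_i$.
\end{theorem}

Since $m_s$ has degree $2-s$, the last assertion forces $m_s=0$ for $s>2$. Theorem~\ref{thm:formal} is therefore contained in Theorem~\ref{thm:weights}.

Let $\rho:\pi_1(X)\to\GL_r(\Qb)$ be the monodromy of $V$, and let $R_\rho$ be the complete local $\Qb$-algebra which classifies continuous lifts of $\rho$ to Artinian local $\Qb$-algebras.

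\begin{corollary}\label{cor:def}
The ring $R_\rho$ is a quotient of a power series ring by polynomials which are homogeneous for some positive integer weights on the variables. If $X$ is proper, then $R_\rho$ is the completed local ring at the origin of the quadratic cone
\[
\left\{u\in Z^1(\pi_1(X),\End V)\ :\ u\cup u=0\ \text{ in }\HH^2(X,\End V)\right\}.
\]
\end{corollary}

For open varieties this also says something about complex local systems.

\begin{corollary}\label{cor:complex}
Let $\Gamma$ be the topological fundamental group of a smooth connected complex variety. The completed local ring of the scheme $\Hom(\Gamma,\GL_r)$ at any semisimple complex representation is weighted homogeneous, with positive weights.
\end{corollary}

\begin{Remark}
For representations with finite image, Corollary~\ref{cor:complex} is due to Kapovich--Millson \cite{KM98}, who also determine the weights. Their method is developed further by Lef\`evre \cite{Lef19}, and related twistor structures on deformation rings appear in \cite{BBT24}. Our proof uses no Hodge theory.
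\end{Remark}

\subsection{Notation}
We write $G=\pi_1(X,b)$ for the \'etale fundamental group. A local system is a continuous representation of $G$ over $\Qb$ which is defined over a finite extension of $\Q_\ell$. The ring of integers of a sufficiently large such extension is denoted by $\cO$.

A \textit{coefficient ring} is a complete Noetherian local $\cO$-algebra $(R,\fm)$ with finite residue field. A \textit{point} of $R$ is an $\cO$-algebra homomorphism $y:R\to\Qb$ whose image is finite over $\cO$. Recall that $R[1/\ell]$ is a Jacobson ring whose maximal ideals are given by the kernels of points. For an $\cO$-algebra automorphism $\sigma$ of $R$, we let $I(\sigma)$ be the ideal generated by all $\sigma(x)-x$.

When $k=\overline{\F}_p$, we fix a model $X_0$ of $X$ over a finite field $\F_q$ for which $b$ is a rational point. Then $\pi_1(X_0,b)=G\rtimes\Phi^{\widehat{\Z}}$, where $\Phi$ is the geometric Frobenius at $b$. Conjugation by $\Phi$ permutes the isomorphism classes of semisimple local systems, and a class is \textit{arithmetic} if its orbit is finite.

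\subsection{Weights and formality}
Suppose that $V$ is arithmetic. A power of Frobenius then acts on $\cC(V)$, and one can choose a minimal model whose operations respect the weights of its eigenvalues. This argument goes back to Deligne and Sullivan \cite{Del80,Sul77}.

For general $V$ there is no such action. Frobenius only identifies $\cC(V)$ with the cochain algebra of another local system. It does follow, however, that the set of counterexamples to Theorem~\ref{thm:weights} is stable under Frobenius. We would like to show that this set, if it is non-empty, has an arithmetic member.

\subsection{Transfer from arithmetic local systems}
This is the strategy by which Drinfeld \cite{Dri01} deduced Kashiwara's conjecture for complex varieties from a conjecture of de Jong. In our situation it raises three problems:
\begin{enumerate}[(i)]
\item Replace the conclusion of Theorem~\ref{thm:weights} by a sequence of constructible conditions.
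\item Construct minimal models in families over $\ell$-adic deformation spaces.
\item Show that arithmetic points are dense in every Frobenius-stable family.
\end{enumerate}
Our treatment of (i) and (ii) is in the spirit of the work of Kaledin and Lunts \cite{Kal07,Lun10} on formality in families.

Problem (iii) is the Strong Conjecture of Esnault--Kerz \cite{EK22}. They proved it in rank one for proper varieties and tori \cite{EK21}, and for tame local systems of rank two on the thrice-punctured line. We know of no published proof of the general case, so we include one for odd $\ell$. The difficulty is that a Frobenius-stable family may be very singular, so that its fixed points appear to be cut out by too many equations. We get around this with a non-archimedean Schwarz lemma.

\subsection{Remarks on the hypotheses}
The assumption that $\ell$ is odd enters only through de Jong's conjecture, Theorem~\ref{thm:dJ} below, which we use in ranks at most $r=\dim V$. We quote it from Gaitsgory \cite{Gai07}, as in \cite{EK22}. His paper gives the argument in detail for $\ell>2r$ and indicates in an appendix the changes needed for all odd $\ell$; it takes as given the theory of sheaves with coefficients in $\F(\!(t)\!)$, including the geometric Satake equivalence. In Corollary~\ref{cor:complex} we may take $\ell$ as large as we wish. We prove nothing for $\ell=2$.

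The grading in Theorem~\ref{thm:weights} is obtained by an existence argument. We do not claim that it is canonical, and for open varieties we give no upper bound on the weights.

\subsection{Outline}
Section~\ref{sec:models} recalls minimal models, solves problem (i), and treats arithmetic local systems. Problem (iii) occupies Sections~\ref{sec:schwarz} and~\ref{sec:density}, of which the first is pure commutative algebra. In Section~\ref{sec:families} we solve problem (ii) and prove Theorem~\ref{thm:weights}. The two corollaries are derived in Section~\ref{sec:example}. The appendix collects what we need on cochain algebras, and reduces the theorem to $k=\overline{\F}_p$.

\section{Minimal models and weights}\label{sec:models}

In this section we express Theorem~\ref{thm:weights} in terms of finite truncations of a minimal model. We then check the resulting conditions for arithmetic local systems, where the argument is classical.

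\subsection{Minimal models}
A \textit{minimal $A_\infty$-structure} on a graded module $H$ consists of maps $m_s:H^{\otimes s}\to H$ of degree $2-s$, for $s\geq2$, such that the associated coderivation of the tensor coalgebra $\bigoplus_{s\geq1}H[1]^{\otimes s}$ has square zero. A \textit{minimal model} of a differential graded algebra $\mathcal{B}$ is such a structure together with an $A_\infty$-quasi-isomorphism $H\to\mathcal{B}$. Then $m_2$ is the product on cohomology. See \cite{Kad80,Kel01} for the following.

\begin{theorem}[Kadeishvili]\label{thm:kad}
A differential graded algebra over a commutative ring has a minimal model if its cohomology modules are free. Over a field, every quasi-isomorphism of differential graded algebras induces an isomorphism between any minimal models of the two, whose linear term is the induced map on cohomology.
\end{theorem}

Over a field, $\mathcal{B}$ is formal if and only if it has a minimal model with $m_s=0$ for $s>2$.

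\subsection{Truncations}\label{sec:trunc}
Let $H$ be a graded $\Q$-vector space with a basis $e_1,\ldots,e_h$ of degrees $d_1,\ldots,d_h$. For $n\geq2$, let $\bM_n$ be the affine space of all tuples $(m_2,\ldots,m_n)$ of maps $m_s:H^{\otimes s}\to H$ of degree $2-s$. We view these as coderivations of the finite-dimensional coalgebra $\bigoplus_{s=1}^nH[1]^{\otimes s}$.

The degree-preserving automorphisms of this coalgebra form a linear algebraic group $\bG_n$, which acts on $\bM_n$ by conjugation. It is the semidirect product of $\prod_i\GL(H^i)$ and a unipotent normal subgroup. The isomorphism classes of minimal $A_\infty$-structures on $H\otimes\Qb$ are their orbits under $\varprojlim\bG_n(\Qb)$.

Call $w\in\Z^h$ \textit{admissible} if $w_a\geq d_a$ for all $a$, with equality for all $a$ in case $X$ is proper. The tuples which preserve the grading giving $e_a$ the weight $w_a$ form a coordinate subspace of $\bM_n$. Let $\bW_n$ be the union of these subspaces over all admissible $w$. As $\bM_n$ has only finitely many coordinate subspaces, $\bW_n$ is closed. By Chevalley's theorem, $\bG_n\cdot\bW_n$ is a constructible subset of $\bM_n$.

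\begin{Definition}
A local system $V$ is \textit{$n$-graded} if the operations $(m_2,\ldots,m_n)$ of a minimal model of $\cC(V)$, written in a homogeneous basis, lie in $\bG_n\cdot\bW_n$.
\end{Definition}

By Theorem~\ref{thm:kad}, this depends only on the quasi-isomorphism class of $\cC(V)$.

\begin{lemma}\label{lemma:limit}
If $V$ is $n$-graded for every $n$, then Theorem~\ref{thm:weights} holds for $V$.
\end{lemma}
\begin{proof}
Fix a minimal model $m=(m_s)$. Let $Y_n$ be the closed subvariety of $\bG_{n,\Qb}$ of elements that send $(m_2,\ldots,m_n)$ into $\bW_n$. Each $Y_n$ is non-empty, and truncation maps $Y_{n+1}$ to $Y_n$. The direct limit of their coordinate rings is a non-zero, countably generated $\Qb$-algebra. Since $\Qb$ is uncountable and algebraically closed, this algebra has a $\Qb$-point. So we may replace $m$ by an isomorphic structure all of whose truncations lie in the sets $\bW_n$.

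Let $L_n\subset\Q^h$ be the subspace of weight vectors preserved by $m_2,\ldots,m_n$. Every $L_n$ contains an admissible vector. The $L_n$ decrease, so they are eventually constant, and some admissible vector lies in all of them.
\end{proof}

\subsection{Arithmetic local systems}
Let $k=\overline{\F}_p$. We use the following form of the theory of weights. It combines \cite[1.3.4, 3.3.4, 3.3.5]{Del80} with the purity of irreducible sheaves whose determinant has finite order \cite[VII.7]{Laf02}, \cite[\S1]{Del12}.

\begin{theorem}[Deligne, Lafforgue]\label{thm:DL}
Let $V_1,\ldots,V_t$ be irreducible local systems whose classes are fixed by $\Phi^m$. They extend to Weil sheaves on $X_0\otimes\F_{q^m}$ which are pure of weight $0$. The eigenvalues of Frobenius on $\HH^i(X,\Hom(V_a,V_c))$ then have integer weights at least $i$, and exactly $i$ if $X$ is proper.
\end{theorem}

\begin{prop}\label{prop:arith}
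An arithmetic local system $V$ is $n$-graded for every $n$.
\end{prop}
\begin{proof}
Some power of $\Phi$ fixes every irreducible summand of $V$. Give the summands the Weil structures of Theorem~\ref{thm:DL}. Frobenius then acts on $\cC(V)$ by an algebra automorphism, and we write $F$ for its action on cohomology. By Theorem~\ref{thm:kad}, there is $\phi\in\bG_n(\Qb)$ which fixes $(m_2,\ldots,m_n)$ and has linear term $F$.

The stabiliser of $(m_2,\ldots,m_n)$ is a closed subgroup, so it contains the semisimple part of $\phi$. In characteristic zero, a diagonalisable subgroup can be conjugated into a given Levi factor by an element of the unipotent radical. After moving $(m_2,\ldots,m_n)$ in its orbit, we may therefore assume that it commutes with the semisimple part of $F$. The weights of the eigenvalues of $F$, in an eigenbasis, form an admissible vector preserved by $m_2,\ldots,m_n$.
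\end{proof}

\section{Periodic points I: a Schwarz lemma}\label{sec:schwarz}

To reach the remaining local systems we need a supply of periodic points of Frobenius. Here we produce them for an arbitrary automorphism of a coefficient ring, provided that its periodic points are isolated modulo $\ell$. Throughout this section, $R$ is a coefficient ring which is a domain of characteristic zero and dimension $d+1$.

\subsection{Functions vanishing on a fibre}
The next lemma is a special case of a theorem of Ratliff \cite{Rat74} on integral closures of parameter ideals. We give a direct proof.

\begin{lemma}\label{lemma:schwarz}
Let $\ell,u_1,\ldots,u_d$ be a system of parameters of $R$. If $g\in R$ lies in $(u_1,\ldots,u_d)R[1/\ell]$, then for every point $y$ we have
\[
|y(g)|\leq\max_j|y(u_j)|.
\]
\end{lemma}
\begin{proof}
The ring $R$ is finite over the power series ring $B=\cO[\![u_1,\ldots,u_d]\!]$, which is normal. So the characteristic polynomial $T^s+b_1T^{s-1}+\cdots+b_s$ of $g$ for the extension $\Frac R/\Frac B$ has coefficients in $B$.

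Write $\ell^cg=\sum u_jr_j$ with $r_j\in R$. Expanding the elementary symmetric functions of the conjugates of this sum shows that $\ell^{ci}b_i$ is a form of degree $i$ in the $u_j$. Its coefficients lie in $\Frac B$ and are integral over $B$, so they lie in $B$. Thus $\ell^{ci}b_i\in(u_1,\ldots,u_d)^iB$. The quotient of $B$ by this ideal has no $\ell$-torsion, so $b_i$ itself lies in it.

Hence $|y(b_i)|\leq\max_j|y(u_j)|^i$ for all $i$, and the bound on the root $y(g)$ follows from the ultrametric inequality.
\end{proof}

\subsection{A choice of coordinates}
Let $\Phi$ be an $\cO$-algebra automorphism of $R$ such that
\begin{equation}\label{eqn:isolated}
R/(\ell,I(\Phi^n))\ \text{ is finite for all }n\geq1.
\end{equation}
Put $\sigma_n=\Phi^{n!}$. As the rings $R/\fm^N$ are finite, we have $I(\sigma_n)\subset\fm^N$ once $n$ is large in terms of $N$.

\begin{lemma}\label{lemma:coords}
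There is a system of parameters $\ell,t_1,\ldots,t_d$ such that, for every $n$, the elements $\ell$ and $u_{n,j}=\sigma_n(t_j)-t_j$ also form a system of parameters.
\end{lemma}
\begin{proof}
Let $1\leq j\leq d$, and suppose that $t_1,\ldots,t_{j-1}\in\fm$ have been chosen so that the rings
\[
R/(\ell,t_1,\ldots,t_{j-1})\qquad\text{and}\qquad R/(\ell,u_{n,1},\ldots,u_{n,j-1})\quad(n\geq1)
\]
all have dimension $d-j+1$. We need $t_j$ to avoid the primes of dimension $d-j+1$ of the first ring. We also need it to avoid the sets
\[
N(n,\fq)=\{x\in\fm:\sigma_n(x)-x\in\fq\},
\]
where $\fq$ is a prime of dimension $d-j+1$ of the ring with index $n$. These are countably many closed subgroups of the compact group $\fm$. By Baire's theorem it suffices to show that none of them is open.

This is clear for the primes, which are not maximal. Suppose that $N(n,\fq)$ contains $\fm^c$, and choose $z\in\fm^c\setminus\fq$. For any $x\in R$, the identity
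\[
(\sigma_n(x)-x)z=(\sigma_n(xz)-xz)-\sigma_n(x)(\sigma_n(z)-z)
\]
shows that $\sigma_n(x)-x\in\fq$. So $\fq$ contains $\ell$ and $I(\sigma_n)$, contrary to \eqref{eqn:isolated}.
\end{proof}

\subsection{Density of the fixed schemes}
The ideal $I(\sigma_n)$ may need many generators. We show that it agrees with $(u_{n,1},\ldots,u_{n,d})$ up to a factor which does not tend to zero with $n$.

\begin{prop}\label{prop:fixed}
If \eqref{eqn:isolated} holds, then $\bigcap_{n\geq1}I(\Phi^n)R[1/\ell]=0$.
\end{prop}
\begin{proof}
If $d=0$, then $\Phi$ has finite order, so assume $d\geq1$. Choose the $t_j$ as in Lemma~\ref{lemma:coords}, and put $A=\cO[\![t_1,\ldots,t_d]\!]$ and $J_n=(u_{n,1},\ldots,u_{n,d})$. The extension $A\subset R$ is finite and generically separable. Multiplying the separability idempotent by a suitable non-zero element of $A$, we find $e=\sum a_i\otimes b_i\in R\otimes_AR$ with
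\[
(x\otimes1-1\otimes x)e=0\quad\text{for all }x\in R,\qquad \delta:=\sum a_ib_i\neq0.
\]
On $A$, the automorphism $\sigma_n$ agrees with the identity modulo $J_n$. Hence $x\otimes x'\mapsto x\sigma_n(x')$ defines a ring homomorphism $R\otimes_AR\to R/J_n$. Applying it to the relation above gives
\begin{equation}\label{eqn:delta}
\delta_nI(\sigma_n)\subset J_n,\qquad\text{where }\delta_n=\sum a_i\sigma_n(b_i).
\end{equation}

Suppose that a non-zero $f\in R$ lies in $I(\sigma_n)R[1/\ell]$ for all $n$, and choose a point $y$ with $y(f\delta)\neq0$. By \eqref{eqn:delta} we have $f\delta_n\in J_nR[1/\ell]$, so Lemma~\ref{lemma:schwarz} gives
\[
|y(f\delta_n)|\leq\max_j|y(u_{n,j})|.
\]
As $n\to\infty$, we have $\delta_n\to\delta$ and $u_{n,j}\to0$ in $R$. Therefore $y(f\delta)=0$, a contradiction.
\end{proof}

\section{Periodic points II: deformation spaces}\label{sec:density}

We now apply the preceding section to Frobenius, with $k=\overline{\F}_p$. Condition \eqref{eqn:isolated} comes from de Jong's conjecture, and weights show that the fixed schemes are reduced in characteristic zero.

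\subsection{Determinants}
Fix a continuous representation $\overline{\rho}$ of $G$ of dimension $r$ over the residue field of $\cO$. After enlarging $\F_q$, it is fixed by $\Phi$. For every open subgroup $U\subset G$ the group $\Hom(U,\F_\ell)$ is finite, being the first \'etale cohomology group of a variety. So the following applies; see \cite{Che14} and \cite[Proposition~3.6]{WE18}, as well as \cite[\S4]{EK22}.

\begin{theorem}[Chenevier, Wang-Erickson]\label{thm:det}
The continuous determinants on $G$ which lift that of $\overline{\rho}$ are classified by a coefficient ring $\Rps$, with the following properties.
\begin{enumerate}[(a)]
\item It is topologically generated by the coefficients of the universal characteristic polynomials of the elements of $G$.
\item Its points $y$ correspond to the semisimple local systems $V_y$ whose reduction has the same semisimplification as $\overline{\rho}$.
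\item The universal determinant factors through an $\Rps$-algebra $E$ which is finite as a module. The map $G\to E^\times$ is continuous, and its image spans $E$.
\item For every homomorphism from $\Rps$ to an algebraically closed field $K$, the induced determinant comes from a semisimple representation of $E\otimes K$.
\end{enumerate}
\end{theorem}

Frobenius acts on $\Rps$, and $V_y$ is arithmetic if and only if $y$ kills $I(\Phi^n)$ for some $n$.

\subsection{Fixed points modulo $\ell$}
The next statement is \cite[Conjecture~2.3]{dJ01}, proved in \cite{Gai07}.

\begin{theorem}[de Jong, Gaitsgory]\label{thm:dJ}
Let $K$ be a local field of odd characteristic $\ell\neq p$. Under any continuous representation $\pi_1(X_0\otimes\F_{q^m})\to\GL_s(K)$, the image of $G$ is finite.
\end{theorem}

\begin{lemma}\label{lemma:modl}
For every $n\geq1$, the ring $\Rps/(\ell,I(\Phi^n))$ is finite.
\end{lemma}
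\begin{proof}
If not, it has a quotient $A$ which is a domain of dimension one. By Theorem~\ref{thm:det}(c) and (d), the determinant over $A$ comes from a direct sum of continuous, absolutely irreducible representations of $G$ over a finite extension $K$ of the local field $\Frac A$. By the Brauer--Nesbitt theorem, $\Phi^n$ permutes their isomorphism classes.

Let $\tau$ be one of them, of dimension $s$. There are $m\geq1$ and $P\in\GL_s(K)$ with $\tau(\Phi^mg\Phi^{-m})=P\tau(g)P^{-1}$. Replacing $(m,P)$ by $(ms,P^s/\det P)$, we may assume that $\det P=1$. The span of $\tau(G)$ over the integers of $K$ is a lattice in the matrix algebra, and its normaliser in $\mathrm{SL}_s(K)$ is a compact group containing $P$. So $\Phi^m\mapsto P$ extends $\tau$ continuously to $\pi_1(X_0\otimes\F_{q^m})$, and $\tau(G)$ is finite by Theorem~\ref{thm:dJ}.

All the characteristic polynomials therefore have coefficients in the finite field of constants of $\Frac A$. By Theorem~\ref{thm:det}(a) the ring $A$ is finite, a contradiction.
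\end{proof}

\subsection{Fixed points in characteristic zero}
By Lemma~\ref{lemma:modl}, the ring $\Rps/I(\Phi^n)$ is finite over $\cO$. The following weight argument is close to one used by Litt \cite{Lit21}. We need it at reducible points as well.

\begin{lemma}\label{lemma:reduced}
For every $n\geq1$, the ring $(\Rps/I(\Phi^n))[1/\ell]$ is a finite product of fields.
\end{lemma}
\begin{proof}
It suffices to show that every $\cO$-algebra homomorphism from $\Rps/I(\Phi^n)$ to the dual numbers $\Qb[\varepsilon]$ takes values in $\Qb$. Let $T:\Qb[G]\to\Qb[\varepsilon]$ be the corresponding trace, which is invariant under $\Phi^n$. In characteristic zero the trace determines the characteristic polynomials, so we must show that $T$ takes values in $\Qb$.

Let $Q$ be the quotient of $\Qb[G]$ by the two-sided ideal of all $x$ with $T(x\,\Qb[G])=0$. It is a subquotient of $E\otimes\Qb[\varepsilon]$. Hence $Q$ is finite-dimensional, and its finite-dimensional modules are local systems. The automorphism $\Phi^n$ acts on $Q$ and permutes its simple modules $V_1,\ldots,V_t$. Choose a multiple $m$ of $n$ such that $\Phi^m$ fixes each of them, and give them the Weil structures of Theorem~\ref{thm:DL}.

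Let $J$ be the radical of $Q$. Its action on extensions of simple modules gives a canonical, hence $\Phi^m$-equivariant, isomorphism
\[
J/J^2\simeq\bigoplus_{a,c}\Ext^1_Q(V_a,V_c)^*\otimes\Hom(V_a,V_c).
\]
Here $\Ext^1_Q(V_a,V_c)$ is a subspace of $\HH^1(X,\Hom(V_a,V_c))$, so it has positive weights. The vector space $\Hom(V_a,V_c)$ has weight $0$, because $\Phi$ is the Frobenius of a point. So $J/J^2$ has negative weights. The same then holds for $J^i/J^{i+1}$, a quotient of $(J/J^2)^{\otimes i}$. Thus $\Phi^m-1$ is invertible on $J$, and $T(J)=0$.

It follows that $T=\sum c_a\tr_{V_a}$ with $c_a\in\Qb[\varepsilon]$. Now $T$ satisfies the identity of Frobenius for a pseudocharacter of dimension $r$. Evaluated on $r+1$ copies of an idempotent of rank one in $\End V_a$, this identity reads
\[
c_a(c_a-1)\cdots(c_a-r)=0.
\]
Hence every $c_a$ is an integer.
\end{proof}

\begin{corollary}\label{cor:density}
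Let $\fp$ be a prime of $\Rps$ which does not contain $\ell$ and is stable under a power of $\Phi$. Then the arithmetic points are Zariski dense in $\Spec\Rps/\fp$.
\end{corollary}
\begin{proof}
Replace $\Phi$ by that power, and put $R=\Rps/\fp$. By Lemma~\ref{lemma:modl}, condition \eqref{eqn:isolated} holds for $R$. By Lemma~\ref{lemma:reduced}, each $(R/I(\Phi^n))[1/\ell]$ is a product of fields. So an element of $R$ which vanishes at all arithmetic points lies in every $I(\Phi^n)R[1/\ell]$, and it is zero by Proposition~\ref{prop:fixed}.
\end{proof}

\section{Minimal models in families}\label{sec:families}

The ring $\Rps$ need not carry a universal local system. We construct one generically on each irreducible closed subset, together with a minimal model, and then assemble the proof of the main theorem.

\subsection{A generic minimal model}
We keep the notation of Section~\ref{sec:density}.

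\begin{prop}\label{prop:family}
Let $R=\Rps/\fp$, where $\fp$ is a prime not containing $\ell$. There exist a domain $R'\supset R$ finite over $R$, a non-zero $f\in\ell R'$, and a minimal $A_\infty$-algebra $H$ which is free of finite rank over $R'[1/f]$, with the following property. For every point $y$ of $R'$ with $y(f)\neq0$, the algebra $H\otimes_y\Qb$ is a minimal model of $\cC(V_y)$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:det}(d), there are a finite extension $K$ of $\Frac R$ and a representation of $E\otimes K$ on $K^r$ which has the given determinant and whose image is a product of matrix algebras. Let $R'$ be the integral closure of $R$ in $K$. It is finite over the complete ring $R$, and it is a coefficient ring.

Let $\Lambda$ be the image of $E\otimes R'$ in $\End(K^r)$, and put $M=\Lambda\cdot(R')^r$. This is a finite $R'$-module with a continuous action of $G$. Put $\mathcal{A}=\End_{R'}M$. By Lemma~\ref{lemma:basechange}(a), the total cohomology $\HH^\bullet(X,\mathcal{A})$ is finite over $R'$. So we can choose a non-zero $f\in\ell R'$ such that:
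\begin{itemize}
\item $R'[1/f]$ is regular;
\item $\Lambda[1/f]$ is a product of matrix algebras over $R'[1/f]$;
\item $M[1/f]$ and all the $\HH^i(X,\mathcal{A})[1/f]$ are free.
\end{itemize}
By Theorem~\ref{thm:kad}, the algebra $\cC(X,\mathcal{A})[1/f]$ has a minimal model $H$.

Let $y(f)\neq0$. The group $G$ acts on $M\otimes_y\Qb$ through the semisimple algebra $\Lambda\otimes_y\Qb$, which it spans. So this local system is semisimple. It has the same characteristic polynomials as $V_y$, and is therefore isomorphic to $V_y$. We obtain an $A_\infty$-morphism
\[
H\otimes_y\Qb\lra\cC(X,\mathcal{A})\otimes_y\Qb\lra\cC(V_y),
\]
and it is a quasi-isomorphism by Lemma~\ref{lemma:basechange}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weights}}
By Proposition~\ref{prop:special}, we may assume that $k=\overline{\F}_p$. Let $\overline{\rho}$ be the reduction of a lattice in $V$, and fix $n\geq2$. In view of Lemma~\ref{lemma:limit}, it is enough to show that the set
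\[
\Sigma=\{\text{points }y\text{ of }\Rps\ :\ V_y\text{ is not $n$-graded}\}
\]
is empty. Suppose it is not.

Frobenius is induced by an automorphism of the scheme $X$, so it does not change the isomorphism class of $\cC(V_y)$. Hence $\Sigma$ is stable under $\Phi$. Let $\Spec R$ be an irreducible component of its Zariski closure, with the reduced structure. Then $R$ is a domain of characteristic zero, it is stable under a power of $\Phi$, and the points of $\Sigma$ lying on $\Spec R$ are dense in it. By Corollary~\ref{cor:density}, the arithmetic points are dense in $\Spec R$ as well.

Choose $R'$, $f$ and $H$ as in Proposition~\ref{prop:family}. Every point of $R$ extends to $R'$, and every non-zero element of $R'$ divides a non-zero element of $R$. So both the points above $\Sigma$ and the points above arithmetic points are dense in $\Spec R'[1/f]$.

In a homogeneous basis of $H$, the operations $m_2,\ldots,m_n$ define a morphism
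\[
\Spec R'[1/f]\lra\bM_n.
\]
Let $U$ be the inverse image of $\bG_n\cdot\bW_n$. It is a constructible set, and it contains a point $y$ exactly when $V_y$ is $n$-graded. By Proposition~\ref{prop:arith}, it contains the arithmetic points. Being dense and constructible, it contains a non-empty open set. It therefore contains a point above $\Sigma$, which is absurd. This proves Theorem~\ref{thm:weights}, and with it Theorem~\ref{thm:formal}. \qed

\section{Example: representation varieties}\label{sec:example}

We now translate the result into a statement about deformations. The translation is standard, and follows Goldman--Millson \cite{GM88}.

\subsection{The $\ell$-adic deformation ring}

\begin{proof}[Proof of Corollary~\ref{cor:def}]
Let $B$ be an Artinian local $\Qb$-algebra. A continuous lift of $\rho$ to $B$ has the form $g\mapsto(1+u(g))\rho(g)$, where $u$ is a continuous $1$-cochain on $G$ with values in $\End V\otimes\fm_B$ and
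\[
du+u\cup u=0.
\]
Conjugation by $1+\End V\otimes\fm_B$ is gauge equivalence. So the functor $\mathrm{Def}_\rho$ of lifts up to conjugation is the deformation functor of the algebra of continuous group cochains.

By \S\ref{sec:groupcochains} and \cite[Theorem~2.4]{GM88}, it is also the deformation functor of $\cC(V)$, and hence that of the minimal model in Theorem~\ref{thm:weights}; see \cite[\S4.4]{Kon03}. A hull $R_0$ of $\mathrm{Def}_\rho$ is then given by the formal subscheme of $H^1$ on which
\begin{equation}\label{eqn:MC}
\sum_{s\geq2}\pm\,m_s(u,\ldots,u)=0\quad\text{in }H^2.
\end{equation}
The coordinates on $H^1$ have positive weights. The components of \eqref{eqn:MC} in $H^2_w$ are homogeneous of weight $w$, and so are polynomials. If $X$ is proper, the equation is simply $u\cup u=0$.

Finally, the functor of lifts is formally smooth over $\mathrm{Def}_\rho$. Hence $R_\rho$ is a power series ring over $R_0$ in $\dim Z^1-\dim H^1$ variables. We give these variables weight $1$.
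\end{proof}

\subsection{Complex local systems}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
Let $\rho:\Gamma\to\GL_r(\CC)$ be semisimple. As $\Gamma$ is finitely generated, $\rho$ takes values in $\GL_r(A)$ for a finitely generated subring $A\subset\CC$. By \cite{Cas76}, this ring embeds in $\Z_\ell$ for infinitely many $\ell$. Choose an odd such $\ell$, and extend the embedding to an isomorphism $\CC\simeq\Qb$. Then $\rho$ extends continuously to the profinite completion of $\Gamma$, which is the \'etale fundamental group.

Consider a lift of $\rho|_\Gamma$ to an Artinian local $\Qb$-algebra $B$. Each of its matrix entries is the sum of an element of $\Z_\ell$ and a nilpotent element. The entries of finitely many generators and their inverses therefore generate a finite $\Z_\ell$-subalgebra of $B$. So the lift also extends continuously. It follows that the completed local ring of $\Hom(\Gamma,\GL_r)$ at $\rho$ is $R_\rho$, and Corollary~\ref{cor:def} applies with $k=\CC$.
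\end{proof}

\appendix

\section{Background on cochain algebras and specialisation}\label{sec:app}

This appendix fixes a functorial model for \'etale cochains and records the standard properties used above.

\subsection{Godement cochains}
Fix one sufficiently large algebraically closed field of each characteristic. For a scheme $Y$ and an \'etale sheaf $\mathcal{F}$, form the Godement resolution of $\mathcal{F}$ using all points of $Y$ with values in these fields \cite[XVII, 4.2]{SGA4}. Let $\cC(Y,\mathcal{F})$ be its complex of global sections. It computes $\HH^\bullet(Y,\mathcal{F})$, is exact in $\mathcal{F}$, and is contravariant in $Y$. When $\mathcal{F}$ is a sheaf of rings, the Alexander--Whitney product makes it a differential graded algebra.

Let $R$ be a coefficient ring, and let $M$ be a finite $R$-module with a continuous action of $\pi_1(Y)$. We put
\[
\cC(Y,M)=\varprojlim_j\cC(Y,M/\fm^jM).
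\]
The transition maps are surjective, and by the Artin--Rees lemma this functor is exact in $M$. For a local system $V$ on $X$ with a stable $\cO$-lattice $L$, we define $\cC(V)=\cC(X,\End L)\otimes_{\cO}\Qb$. By exactness it does not depend on the integral structure.

\subsection{Cohomology in families}

\begin{lemma}\label{lemma:basechange}
Let $M$ be a finite $R$-module with a continuous action of $G$.
\begin{enumerate}[(a)]
\item The $R$-modules $\HH^i(X,M)$ are finite, and vanish for $i>2\dim X$.
\item Let $y$ be a point with kernel $\fp$. Suppose that $R_\fp$ is regular, and that $M_\fp$ and all the $\HH^i(X,M)_\fp$ are free. Then the natural map $\HH^i(X,M)\otimes_y\Qb\to\HH^i(X,M\otimes_y\Qb)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
The groups $\HH^i(X,M/\fm^jM)$ are finite and vanish for $i>2\dim X$, and $\HH^i(X,M)$ is their inverse limit. For finite generation we use induction on the dimension of the support of $M$. After dividing by the largest submodule of finite length, we may assume that some $x\in\fm$ is a non-zero-divisor on $M$. Then $\HH^i(X,M)/x$ embeds in $\HH^i(X,M/xM)$, and the topological Nakayama lemma gives (a).

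For (b), choose $x_1,\ldots,x_d\in\fp$ forming a regular system of parameters of $R_\fp$, and put $M_j=M/(x_1,\ldots,x_j)M$. The functor $N\mapsto\cC(X,N)_\fp$ is exact and kills every $N$ with $N_\fp=0$. So multiplication by $x_j$ on $M_{j-1}$ gives a long exact sequence of localised cohomology. By induction on $j$, the element $x_j$ is injective on each $\HH^i(X,M_{j-1})_\fp$, and
\[
\HH^i(X,M_j)_\fp=\HH^i(X,M)_\fp/(x_1,\ldots,x_j).
\]
The case $j=d$ gives the claim.
\end{proof}

\subsection{Group cochains}\label{sec:groupcochains}
Let $\mathcal{F}$ be a finite locally constant sheaf of rings on $X$. Apply $\cC(-,\mathcal{F})$ to the \v{C}ech nerve of a pointed Galois \'etale cover, take the total complex, and pass to the direct limit over covers. The resulting differential graded algebra receives a quasi-isomorphism from $\cC(X,\mathcal{F})$. It also receives a homomorphism from the continuous cochains of $G$, and the cone of this second map has no cohomology in degrees at most $1$.

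Both properties are preserved by surjective inverse limits. Hence the continuous cochains of $G$ with values in $\End V$ map to an algebra quasi-isomorphic to $\cC(V)$, by a homomorphism which is bijective on $\HH^0$ and $\HH^1$ and injective on $\HH^2$.

\subsection{Specialisation}

\begin{prop}\label{prop:special}
Given $X$ and a semisimple local system $V$, there are a prime $p\neq\ell$, a smooth connected variety $X_s$ over $\overline{\F}_p$, and a semisimple local system $V_s$ on $X_s$, such that $\cC(V)$ and $\cC(V_s)$ are quasi-isomorphic. If $X$ is proper, then so is $X_s$.
\end{prop}
\begin{proof}
Let $Y\to X$ be the connected Galois cover which trivialises the reduction of a lattice in $V$. Spread it out to a Galois cover $\mathcal{Y}\to\mathcal{X}$ of smooth separated schemes over $S$, the spectrum of a finitely generated $\Z[1/\ell]$-subalgebra of $k$. We take them proper if $X$ is proper. By Deligne's generic base change theorem \cite[Th.~finitude, 1.9]{Del77}, we may shrink $S$ so that the higher direct images of $\F_\ell$ under $\mathcal{Y}\to S$ are locally constant and commute with base change.

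Now replace $S$ by its strict henselisation at a geometric point $s$ above a closed point, and lift the map $\Spec k\to S$. The restriction maps
\begin{equation}\label{eqn:restriction}
\HH^i(Y,\F_\ell)\longleftarrow\HH^i(\mathcal{Y},\F_\ell)\lra\HH^i(Y_s,\F_\ell)
\end{equation}
are bijective for all $i$. In particular $\mathcal{Y}$ and $Y_s$ are connected.

For a connected scheme, $\HH^2(\pi_1^{(\ell)},\F_\ell)$ injects into \'etale cohomology, where $\pi_1^{(\ell)}$ denotes the maximal pro-$\ell$ quotient of the fundamental group. A homomorphism of pro-$\ell$ groups which is bijective on $\HH^1$ and injective on $\HH^2$ is an isomorphism \cite[1.6.15]{NSW}. So $Y$, $\mathcal{Y}$ and $Y_s$ have the same group $\pi_1^{(\ell)}$.

The image of $\pi_1(Y)$ in $\GL(V)$ is a pro-$\ell$ group. Hence $V$ extends to $\mathcal{X}$, and its restriction $V_s$ to $X_s$ has the same monodromy group as $V$. In particular $V_s$ is semisimple. On $\mathcal{Y}$, each finite quotient of the lattice in $\End V$ is an iterated extension of copies of $\F_\ell$. By \eqref{eqn:restriction} and the Hochschild--Serre spectral sequence, restriction of cochains from $\mathcal{X}$ to $X$ and to $X_s$ is a quasi-isomorphism for each such quotient. We conclude by passing to the limit.
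\end{proof}

\end{document}
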